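# Stochastic flows and invariant manifolds for parabolic SPDEs with nonlinear multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Kunita's flow theorem for reaction–diffusion systems driven by nonlinear multiplicative noise that is white in time, including space-time white noise. Lipschitz coefficients of class $C^{r,\gamma}$, $r\ge1$, generate a global random dynamical system of class $C^{r,\gamma'}$ for every $\gamma'<\gamma$. The same holds for strongly dissipative drifts of polynomial growth. We deduce smooth stable and unstable manifolds along ergodic stationary solutions. The proof uses only Itô calculus and a local entropy argument.

## 1. Introduction

### 1.1 The problem and earlier work

An Itô equation in $\mathbb R^n$ with Lipschitz $C^{r,\gamma}$ coefficients generates a flow of class $C^{r,\gamma'}$ for every $\gamma'<\gamma$ [K]. The smooth ergodic theory of such equations rests on this fact [A]. For an SPDE, each initial condition comes with its own null set, and Kolmogorov's continuity theorem does not apply. Flows can fail to exist even for linear equations in Hilbert space [DZ, §9.1.2].

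Lin, Neamţu and Zeng [LNZ] identify this as the obstacle to a theory of invariant manifolds for nonlinear multiplicative noise. It has been avoided mainly in three ways.

* **Special noise.** Additive and linear noise are treated in [DLS, MZZ].
* **Pathwise integration in time.** For fractional noise with Hurst index $H>1/2$, unstable manifolds at $0$ are constructed in [GLS] and smooth stable manifolds in [LNZ]. For results based on rough paths, see [HN, GVR2].
* **Singular SPDE methods.** For space-time white noise and smooth coefficients, Hairer and Pardoux [HP] give pathwise solutions locally in time.

The strongest global results are recent. Esquivel and Weber [EW] construct a flow for the scalar Allen–Cahn equation on the circle with multiplicative space-time white noise. They assume $\sigma\in C_b^5$, and $\sigma\in C_b^6$ for differentiability. Esquivel and Schwarzfischer [ES] use a comparison principle to obtain global bounds for scalar equations on the torus with smooth bounded $\sigma$, throughout the subcritical regime. See also Sauer and Steele [SS] for the generalised KPZ equation. Ghani Varzaneh [GV] constructs invariant manifolds for scalar equations with linear drift and noise of regularity $-1-\kappa$, $\kappa<1/3$, and indicates an extension to rougher noise.

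### 1.2 Setting

Let $\mathcal O$ be a flat torus or the closure of a bounded smooth domain in $\mathbb R^d$. Consider the Itô system
$$du_i=\big(\nu_i\Delta u_i+b_i(u)\big)\,dt+\sigma_i(u)\cdot dW,\qquad i=1,\dots,n,\tag{1.1}$$
where $\nu_i>0$, $b_i:\mathbb R^n\to\mathbb R$ and $\sigma_i:\mathbb R^n\to\mathbb R^m$. If there is a boundary, each component satisfies a homogeneous Dirichlet or Neumann condition.

The state space $E$ consists of the continuous maps $\mathcal O\to\mathbb R^n$ whose Dirichlet components vanish on the boundary. We write $|y|=\max_i|y_i|$. The supremum norms over $\mathcal O$ and $I\times\mathcal O$ are $\|\cdot\|$ and $\|\cdot\|_I$. A *dyadic* number is an integer power of $2$.

The noise is $W(t)=\sum_je_j\omega_j(t)$ with $e_j\in L^1(\mathcal O;\mathbb R^m)$. The $\omega_j$ are independent two-sided Brownian motions on their canonical space $(\Omega,\mathbb P)$. This space carries the filtration $(\mathcal F_t)$ of past increments and the Wiener shifts $\theta_h$. We assume the following.

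**(N)** There are $\alpha\in(0,1]$ and $C$ such that every bounded Borel $g$ supported in a ball of radius $\rho\le1$ satisfies
$$|g|_{\mathcal H}^2:=\sum_j\Big(\int_{\mathcal O} g\cdot e_j\Big)^2\le C\rho^{2(d-1+\alpha)}\|g\|^2 .$$

Space-time white noise in $d=1$ has $\alpha=1/2$. Every noise with bounded covariance has $\alpha=1$. In $d\ge2$, a covariance bounded by $C|x-y|^{2\alpha-2}$ satisfies (N). For Riesz kernels this is the whole range allowed by Dalang's condition [Dal].

For locally Lipschitz coefficients and $\mathcal F_s$-measurable $f$, Picard iteration gives a unique maximal mild solution $u^{s,f}$ with $u^{s,f}(s)=f$, as in [W, Dal]. We use one of two growth conditions.

**(A)** $b$ and $\sigma$ are globally Lipschitz.

**(B)** There are $q>0$, $0\le q'<\alpha q/2$ and $c,C>0$ such that
$$|Db(y)|\le C(1+|y|)^q,\qquad |D\sigma(y)|\le C(1+|y|)^{q'},$$
and $\operatorname{sgn}(y_i)\,b_i(y)\le C-c|y|^{q+1}$ whenever $|y_i|=|y|$.

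Condition (B) covers the scalar and vector Allen–Cahn equations. Salins [Sa] uses a condition of this form to exclude explosion for a fixed initial condition.

### 1.3 Results

The first theorem puts the supremum over initial conditions inside the expectation.

**Theorem 1.** *Assume (A). For all $T>0$ and $p\ge1$ there is $C$ such that, for every $f\in E$, every $R>0$ and every countable set $\mathcal D\subset\{g\in E:\|g-f\|\le R\}$,*
$$\mathbb E\sup_{g\in\mathcal D}\|u^{0,g}-u^{0,f}\|_{[0,T]}^p\le CR^p .$$

**Theorem 2 (flow).** *Let $r\ge1$ be an integer and $0<\gamma\le1$. Let $b,\sigma\in C^{r,\gamma}_{\rm loc}$ satisfy (A) or (B). There is a measurable family of maps $\varphi_{s,t}(\omega):E\to E$, $s\le t$, with the following properties.*

1. *For every $s$ and every $\mathcal F_s$-measurable $f$, almost surely $\varphi_{s,t}f=u^{s,f}(t)$ for all $t\ge s$.*
2. *For every $\omega$, the map $(s,t,f)\mapsto\varphi_{s,t}f$ is continuous. For all $s\le s'\le t$ and all $h$,*
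$$\varphi_{s,s}=\mathrm{id},\qquad \varphi_{s',t}\circ\varphi_{s,s'}=\varphi_{s,t},\qquad \varphi_{s,t}(\theta_h\omega)=\varphi_{s+h,t+h}(\omega).$$
3. *For every $\omega$ and $0<\gamma'<\gamma$, the map $\varphi_{s,t}$ is Fréchet $C^{r,\gamma'}$ on every ball. For $s<t$ it maps bounded sets to relatively compact sets. Under (B), almost surely $\varphi_{s,t}(E)$ is relatively compact for all $s<t$.*
4. *Suppose the $C^{r-1,\gamma}$ norm of $(Db,D\sigma)$ on $\{|y|\le R\}$ is $O(R^\ell)$ as $R\to\infty$, where $\ell\ge0$. For every $p>8\ell/\alpha$ and $0<\gamma'<\gamma$ there is a random variable $X$ with all moments finite such that*
$$\sup_{0\le s\le t\le1}\log^+\|\varphi_{s,t}\|_{C^{r,\gamma'}(\{\|f\|\le R\})}\le X(1+R)^p\qquad\text{for all }R>0 .$$

A *stationary orbit* consists of three objects:

* an ergodic invertible measure-preserving map $\Theta$ of a Lebesgue space $\hat\Omega$;
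* a measure-preserving map $\omega:\hat\Omega\to\Omega$ with $\omega\circ\Theta=\theta_1\circ\omega$;
* a measurable $Y:\hat\Omega\to E$ with $\varphi_{0,1}(\omega)Y=Y\circ\Theta$.

Put $Y_j=Y\circ\Theta^j$. A deterministic equilibrium is an example. Every ergodic invariant measure of the time-one Markov chain gives another, through the two-sided stationary chain. Under (B) such measures exist, by part 3 and the Krylov–Bogoliubov theorem.

**Theorem 3 (invariant manifolds).** *Assume the hypotheses of Theorem 2, including that of part 4. Let $Y$ be a stationary orbit with $\mathbb E\|Y\|^p<\infty$ for some $p>8\ell/\alpha$; under (B) this is automatic. Then the finite Lyapunov exponents of $D\varphi_{0,1}(Y)$ have finite multiplicity and no finite accumulation point.*

*Let $\lambda\neq0$ be a real number that is not an exponent. Let $E=U\oplus S$ be the Oseledets splitting at $\lambda$, where the finite-dimensional space $U$ carries the exponents above $\lambda$. For $0<\gamma'<\gamma$ there is a random $\rho>0$ such that the following holds almost surely.*

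* *If $\lambda<0$, the set*
$$W^s=\Big\{f:\ \sup_{j\ge0}e^{-\lambda j}\|\varphi_{0,j}f-Y_j\|<\rho\Big\}$$
*equals $\{Y+\xi+\psi(\xi):\xi\in V\}$. Here $V$ is an open neighbourhood of $0$ in $S$, and $\psi:V\to U$ is $C^{r,\gamma'}$ with $\psi(0)=0$ and $D\psi(0)=0$. Moreover $\varphi_{0,1}W^s\subset W^s\circ\Theta$.*
* *If $\lambda>0$, let $W^u$ be the set of endpoints $f_0$ of backward orbits $(f_j)_{j\le0}$ with $\sup_{j\le0}e^{-\lambda j}\|f_j-Y_j\|<\rho$. It has the same description with $S$ and $U$ exchanged, and $W^u\subset\varphi_{-1,0}(W^u\circ\Theta^{-1})$.*

### 1.4 What is new

For space-time white noise, Theorem 2 lowers the requirement for a differentiable flow from $C_b^6$ to $C^{1,\gamma}$, which is Kunita's hypothesis. It also allows unbounded $\sigma$, systems with no comparison principle, boundaries, and equations with no damping. The regularity required of the coefficients does not increase as $\alpha\downarrow0$. To our knowledge, Theorem 1 is new even for the scalar stochastic heat equation, and Theorem 3 is the first proved stable manifold theorem for nonlinear multiplicative space-time white noise.

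There are two limitations. We need the noise to be white in time, which the pathwise results above do not. We also do not decide whether merely Lipschitz coefficients give a flow that is continuous everywhere.

**Method.** Everything follows from Proposition 4, which controls the stochastic convolutions of all solutions on one event.

Over a time $\tau$, a solution is a smooth function plus a stochastic convolution. We discretise the smooth part and run a few Picard steps, which produces a finite family of adapted processes. This family is too large for a union bound. Near any one point, however, it has only about $\exp(\tau^{-\kappa/2})$ different members, while the martingale estimate we need fails with probability $\exp(-c\tau^{-\kappa})$. A deterministic induction from fine to coarse scales then shows that every solution stays close to the family.

Union bounds over nets of functions appear in Davie's work [Dav], and the reduction to finitely many parameters recalls determining modes [FP]. Treating difference quotients as extra unknowns comes from [K].

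## 2. Standard estimates

Let $P_t=(e^{t\nu_i\Delta})_i$. This semigroup is strongly continuous on $E$, compact for $t>0$, and a supremum-norm contraction in each component. For $t\le2$ and all $j,l$, its kernels satisfy [EI]
$$|\partial_t^j\partial_x^lp_t(x,y)|\le C_{j,l}\,t^{-d/2-j-|l|/2}e^{-c|x-y|^2/t}.\tag{2.1}$$
For bounded progressively measurable fields $g$, put
$$D_{s,t}g=\int_s^tP_{t-t'}g(t')\,dt',\qquad J_{s,t}g=\int_s^tP_{t-t'}\big(g(t')\cdot dW(t')\big).$$
Then $J_{s,t}g=P_{t-s'}J_{s,s'}g+J_{s',t}g$ for $s\le s'\le t$.

Cutting $\mathcal O$ into pieces of diameter comparable to $\sqrt t$ and applying (N) gives
$$|g(y)|\le t^{-d/2}e^{-c|x-y|^2/t}\ \text{ for all }y\quad\Longrightarrow\quad|g|_{\mathcal H}^2\le Ct^{\alpha-1}.\tag{2.2}$$
A continuous local martingale $Z$ starting at $0$ satisfies
$$\mathbb P\big(|Z_t|>\lambda,\ \langle Z\rangle_t\le V\big)\le2e^{-\lambda^2/(2V)}.\tag{2.3}$$

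Let $|g|\le1$. By (2.1) and (2.2), an increment of $J_{s,t}g(x)$ over a distance $h$ in $s$, $t$ or $x$ is a stochastic integral with quadratic variation at most
$$C\int_0^1t^{\alpha-1}\min(1,h/t)^2\,dt\le Ch^\alpha .$$
By (2.3) and ordinary chaining, the $\alpha/4$-Hölder seminorm $[Jg]$ in $(s,t,x)$, for $0\le s\le t\le1$, satisfies
$$\mathbb P([Jg]>\lambda)\le Ce^{-c\lambda^2}.\tag{2.4}$$
The same seminorm of $D_{s,t}g(x)$ is bounded by a deterministic constant.

A *solution* is a continuous adapted $E$-valued process, defined between two stopping times, which satisfies there
$$u(t)=P_{t-s}u(s)+D_{s,t}b(u)+J_{s,t}\sigma(u).\tag{2.5}$$
Unbounded integrands are handled by localisation. We work on the time interval $[0,1]$. The same proofs apply to any compact interval.

## 3. One event for all solutions

In this section the filtered probability space is arbitrary, and $b,\sigma$ may also depend progressively on $(t,x,\omega)$. All bounds on them are uniform in these variables.

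Fix $\kappa\in(0,\alpha/2)$, $N\ge1$ and $\mu_1,\dots,\mu_n\in(0,1]$. Put
$$\mu=\min_i\mu_i,\qquad [\![y]\!]=\max_i|y_i|^{\mu_i}.$$
This quantity satisfies the triangle inequality. For fields it includes a supremum over $\mathcal O$, and a subscript $I$ adds a supremum over $t\in I$. Exponents $\mu_i<1$ are needed only in Section 5.

**Proposition 4.** *There is $C$, depending only on the linear part, on (N), and on $\kappa,N,(\mu_i)$, with the following property. Let $\delta<1$ be dyadic and let $B\subset[-\delta^{-N},\delta^{-N}]^n$ be a closed box. Suppose that on $B$ the coefficients are bounded by $\delta^{-N}$ and satisfy*
$$[\![\delta^{1-\kappa}(b(y)-b(y'))]\!]\le[\![y-y']\!],\qquad[\![\delta^{\alpha/2-\kappa}(\sigma(y)-\sigma(y'))]\!]\le[\![y-y']\!].\tag{3.1}$$
*Then there is an event $G$ with $\mathbb P(G^c)\le C\exp(-\delta^{-\kappa/2})$ such that every solution $u$ satisfies the following almost surely on $G$. On each interval $[s,t]\subset[0,1]$ of length at most $\delta$ on which $u$ is defined and takes values in $B$,*
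$$\|(J_{s,t}\sigma(u))_i\|\le\big(1+\sup_B|\sigma_i|\big)(t-s)^{\alpha/2-\kappa},\qquad i=1,\dots,n.\tag{3.2}$$

The event $G$ does not depend on $u$. Thus (3.2) holds almost surely on $G$ for any countable family of solutions simultaneously.

**Reductions.** Compose $b$ and $\sigma$ with the coordinatewise projection onto $B$. The hypotheses then hold on all of $\mathbb R^n$. By the local property of stochastic integrals, $J_{s,t}\sigma(u)$ and (2.5) are unchanged on intervals where $u$ takes values in $B$. Extend $u$ by zero outside its interval of definition.

Write $\delta=2^{-k_0}$. Below, "large" refers to a threshold depending on the same data as $C$. We may assume that $k_0$ is large, since otherwise we take $G=\emptyset$ and increase $C$.

For $k\ge k_0$, put
$$\tau=\tau_k=2^{-k},\qquad\varepsilon=\varepsilon_k=\tau^2,\qquad\chi=\chi_k=\tau^{\mu\kappa/2},\qquad\eta=\frac{\kappa}{4d+4},\qquad\rho=\tau^{1/2-\eta}.$$
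Note that $|y|\le\tau^{2/\mu}$ implies $[\![y]\!]\le\varepsilon$. Let $t^-=\tau\max(\lfloor t/\tau\rfloor-1,0)$. Then $\tau\le t-t^-<2\tau$ for $t\ge\tau$.

### Step 1. A martingale estimate for locally small families

Fix an integer $Q$ with $Q\alpha/4>N+d+3+2/\mu$. Let $\hat t$ be the largest point of the grid $\tau^Q\mathbb Z$ not exceeding $t$. Partition $\mathcal O$ into $O(\tau^{-Qd})$ Borel sets of diameter at most $\tau^Q$, and choose one grid point in each. Let $\hat x$ be the grid point of the set containing $x$.

Define $J^\circ$ and $D^\circ$ like $J$ and $D$, but with the kernel multiplied by $\mathbf 1_{|x-y|\le\rho}$. Put
$$\hat Jg(t,x)=J^\circ_{t^-,\hat t}\,g(\hat x),\qquad\hat Dg(t,x)=D^\circ_{t^-,\hat t}\,g(\hat x).$$
These fields are progressively measurable. Their values at $(t,x)$ use $g$ only on $[t-2\tau,t]\times\{|y-x|\le2\rho\}$.

**Lemma 5.** *Let $k$ be large. Let $\mathcal G$ be a family of at most $\exp(\tau^{-d-3})$ progressively measurable fields bounded by $2\tau^{-N}$. Suppose their restrictions to any cylinder $[s,s+2\tau]\times\{|y-x|\le\rho\}$ form at most $\exp(\tau^{-\kappa/2})$ different random fields. Outside an event of probability at most $\exp(-\tau^{-\kappa/2})$,*
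$$\|(J_{s,t}g)_i\|\le\tau^{(\alpha-\kappa)/2}\big(\|g_i\|_{[s,t]}+\tau^{2/\mu}\big),\tag{3.3}$$
$$\|J_{t^-,t}g-\hat Jg(t)\|\le\tau^{2/\mu}\tag{3.4}$$
*for all $g\in\mathcal G$, all $i$, and all $[s,t]\subset[0,1]$ with $t-s\le2\tau$.*

*Proof.* Put $e_*=\tau^{1+2/\mu}$. There are at most $\tau^{-C}$ grid triples $(s,t,x)$ with $0\le t-s\le2\tau$.

*Moving to the grid.* Apply (2.4) with $\lambda=\tau^{-d-2}$, and take a union bound over $\mathcal G$. Except with probability $C\exp(\tau^{-d-3}-c\tau^{-2d-4})$, every $g$ has $[Jg]\le2\tau^{-N-d-2}$. By the choice of $Q$, moving each of $s,t,x$ by at most $\tau^Q$ then changes $J_{s,t}g(x)$ by at most $e_*$.

*The far field.* By (2.1) and (2.2), the quadratic variation of $(J-J^\circ)_{s,t}g(x)$ is at most $C\tau^{-2N}\exp(-c\tau^{-2\eta})$. This is smaller than any fixed power of $\tau$. By (2.3) and a union bound, all these integrals at grid triples are at most $e_*$, except with probability $\exp(-1/\tau)$.

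*The near field.* Fix a grid triple, an index $i$ and a dyadic $A\in[e_*,4\tau^{-N}]$. If $|g_i|\le A$ on $[s,t]\times\{|y-x|\le\rho\}$, then the quadratic variation of $(J^\circ_{s,t}g)_i(x)$ is at most $CA^2\tau^\alpha$. Hence the event
$$\Big\{|g_i|\le A\text{ on this cylinder},\quad|(J^\circ_{s,t}g)_i(x)|>\tfrac12A\tau^{(\alpha-\kappa)/2}\Big\}$$
has probability at most $2\exp(-c\tau^{-\kappa})$.

This event depends on $g$ only through its restriction to the cylinder. So there are at most $\tau^{-C}\exp(\tau^{-\kappa/2})$ different events of this form. Outside their union, choosing the least possible $A$ gives
$$|(J^\circ_{s,t}g)_i(x)|\le\tau^{(\alpha-\kappa)/2}\big(\|g_i\|_{[s,t]}+e_*\big).$$

For large $k$, the three exceptional probabilities sum to at most $\exp(-\tau^{-\kappa/2})$. The first two estimates give (3.4). For (3.3), round $s$ up and $t$ down to the grid, and use $3e_*\le\tau^{(\alpha-\kappa)/2}\tau^{2/\mu}$. If $[s,t]$ contains no grid time, compare with $J_{s,s}g=0$ instead. ∎

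The analogue of (3.4) for $D$ and $\hat D$ holds deterministically, by Hölder continuity and Gaussian decay of the kernel.

Suppose (3.3) holds for $g=\sigma(v)-\sigma(v')$. Since $\tau^{(\alpha-\kappa)/2}\le\tau^{\kappa/2}\delta^{\alpha/2-\kappa}$, condition (3.1) gives
$$[\![J_{s,t}(\sigma(v)-\sigma(v'))]\!]\le\chi\big([\![v-v']\!]_{[s,t]}+\varepsilon\big).\tag{3.5}$$
Also $2\tau\le\tau^{\kappa/2}\delta^{1-\kappa}$ for large $k$. So for arbitrary $v,v'$ and $t-s\le2\tau$,
$$[\![D_{s,t}(b(v)-b(v'))]\!]\le\chi\,[\![v-v']\!]_{[s,t]}.\tag{3.6}$$

### Step 2. A finite family of approximate solutions

Divide each interval $[j\tau,(j+1)\tau)$ into intervals of length comparable to $\tau^{1+\eta}$. Cover $\mathcal O$ by a grid of cubes of side comparable to $\tau^{1/2+\eta}$. Call the products *cells*, and use on each cell the affine coordinates that make it a unit cube. The time $t^-$ is constant on each cell.

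Let $\|f\|\le\tau^{-N}$ and $t\ge\tau$. By (2.1), the derivatives of order $j$ of $(t,x)\mapsto P_{t-t^-}f(x)$ in cell coordinates are at most $C_j\tau^{-N+j\eta}$. For cells meeting the boundary, first apply Stein's extension operator in $x$. Fix an integer $M'$ with $(M'+1)\eta>N+2/\mu$. The Taylor polynomial of degree $M'$ then has error $o(\tau^{2/\mu})$ on the cell.

A *code* is a deterministic $\mathbb R^n$-valued function that is a polynomial of degree at most $M'$ on each cell, with coefficients in $\tau^{1+2/\mu}\mathbb Z^n$ of size at most $\tau^{-N-1}$. There are at most $\tau^{-C}$ choices per cell.

Let $u:I\to E$ be any function bounded by $\tau^{-N}$ on an interval $I$. Rounding the Taylor coefficients gives a code $a$ with
$$[\![a(t)-P_{t-t^-}u(t^-)]\!]\le\varepsilon\qquad\text{whenever }t\ge\tau\text{ and }[t^-,t]\subset I.\tag{3.7}$$

Fix an integer $M$ with $M\mu\kappa/2>N+2$. For each code $a$, define adapted fields
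$$v^{a,0}=0,\qquad v^{a,j+1}=a+\hat Db(v^{a,j})+\hat J\sigma(v^{a,j}),\qquad0\le j<M.$$
Let $\mathcal V_k$ be the family of all $v^{a,j}$ with $0\le j\le M$, and set
$$\mathcal G_k=\{\sigma(v),\ \sigma(v)-\sigma(v'):\ v,v'\in\mathcal V_k\cup\mathcal V_{k+1}\}.$$

We check the hypotheses of Lemma 5. There are $O(\tau^{-d-2})$ cells in total, so $\log\#\mathcal G_k\le Ck\tau^{-d-2}\le\tau^{-d-3}$.

For the local count, the restriction of $v^{a,j}$ to $[s,s+2\tau]\times\{|y-x|\le\rho\}$ depends on $a$ only through its restriction to
$$[s-2M\tau,s+2\tau]\times\{|y-x|\le(2M+1)\rho\}.$$
At level $k$ or $k+1$, this set meets $O(\tau^{-(2d+1)\eta})$ cells. Since $(2d+1)\eta<\kappa/2$, the logarithm of the number of restrictions is at most $Ck\tau^{-(2d+1)\eta}\le\tau^{-\kappa/2}$.

Let $G$ be the event that (3.3) and (3.4) hold for $\mathcal G_k$ at every level $k\ge k_0$. It has the required probability, and its definition involves no solution.

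Now fix a solution $u$. The family $\{\sigma(u)-\sigma(v):v\in\mathcal V_k\}$ also satisfies the hypotheses of Lemma 5. The Borel–Cantelli lemma gives:

(∗) Almost surely, for all $k$ beyond a random threshold depending on $u$, inequality (3.5) holds for every pair $(u,v)$ with $v\in\mathcal V_k$.

### Step 3. Descending induction

We now remove the dependence of the threshold on $u$. Fix a sample point in $G$ at which (∗) holds. The rest of the argument is deterministic. In particular we may choose codes depending on the sample point, because our estimates hold for all codes at once.

Let $u$ be defined and $B$-valued on $I=[s_0,t_0]$. Put $I_k=[s_0+4M\tau_k,t_0]$, which may be empty. Consider two statements.

**$(C_k)$** For all $v\in\mathcal V_k$ and all $[s,t]\subset I_{k+1}$ with $t-s\le2\tau_k$,
$$[\![J_{s,t}(\sigma(u)-\sigma(v))]\!]\le\chi_k[\![u-v]\!]_{[s,t]}+\tfrac34\varepsilon_k .$$

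**$(H_k)$** There is $v_k\in\mathcal V_k$ such that $[\![u-v_k]\!]_{I_k}\le5\varepsilon_k$ and, for all $[s,t]\subset I_k$ with $t-s\le2\tau_k$,
$$[\![J_{s,t}(\sigma(u)-\sigma(v_k))]\!]\le\varepsilon_k .$$

*$(C_k)$ implies $(H_k)$.* Choose $a$ as in (3.7). Let $d_j$ be the supremum of $[\![u-v^{a,j}]\!]$ over $[s_0+2(M+j)\tau,t_0]$. These intervals lie in $I_{k+1}$, and the one with $j=M$ is $I_k$. With $v=v^{a,j}$, equation (2.5) gives
$$\begin{aligned}u(t)-v^{a,j+1}(t)={}&\big(P_{t-t^-}u(t^-)-a(t)\big)+D_{t^-,t}(b(u)-b(v))+J_{t^-,t}(\sigma(u)-\sigma(v))\\&+\big(D_{t^-,t}b(v)-\hat Db(v)(t)\big)+\big(J_{t^-,t}\sigma(v)-\hat J\sigma(v)(t)\big).\end{aligned}$$
Estimate the five terms by (3.7), (3.6), $(C_k)$, and the two versions of (3.4). This gives $d_{j+1}\le2\chi d_j+4\varepsilon$. Since $d_0\le\tau^{-N}$, the choice of $M$ yields
$$d_M\le(2\chi)^M\tau^{-N}+\frac{4\varepsilon}{1-2\chi}\le5\varepsilon .$$
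Take $v_k=v^{a,M}$. The second part of $(H_k)$ follows from $(C_k)$, since $5\chi\le1/4$.

*$(H_{k+1})$ implies $(C_k)$.* Split $[s,t]$ into two halves, each of length at most $2\tau_{k+1}$. Since the semigroup is a contraction in each component,
$$[\![J_{s,t}(\sigma(u)-\sigma(v_{k+1}))]\!]\le2\varepsilon_{k+1}=\tfrac12\varepsilon_k .$$
The field $\sigma(v_{k+1})-\sigma(v)$ belongs to $\mathcal G_k$. So (3.5) gives
$$[\![J_{s,t}(\sigma(v_{k+1})-\sigma(v))]\!]\le\chi_k\big([\![u-v]\!]_{[s,t]}+5\varepsilon_{k+1}+\varepsilon_k\big).$$
Adding the two bounds proves $(C_k)$, since $9\chi_k\le1$.

By (∗), statement $(C_k)$ holds for all sufficiently large $k$. Descending induction proves $(H_k)$ for **every** $k\ge k_0$.

### Step 4. Conclusion

Let $A_i=1+\sup_B|\sigma_i|$. Combine $(H_k)$ with (3.3) for $g=\sigma(v_k)$. For $[s,t]\subset I_k$ with $t-s\le2\tau_k$, this gives
$$\|(J_{s,t}\sigma(u))_i\|\le2A_i\tau_k^{(\alpha-\kappa)/2}.$$

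Suppose $t_0-s_0\le\delta$. The sets $I\cap[s_0+4M\tau_k,s_0+8M\tau_k]$ with $\tau_k\le t_0-s_0$ cover $(s_0,t_0]$. Each is a union of at most $2M$ intervals to which the last bound applies. Summing, and using continuity of $J$ at $s_0$, we obtain
$$\|(J_{s_0,t_0}\sigma(u))_i\|\le CA_i(t_0-s_0)^{(\alpha-\kappa)/2}.$$
Since $k_0$ is large, $C\delta^{\kappa/2}\le1$. This proves (3.2) and Proposition 4. ∎

## 4. Bounds uniform in the initial condition

**Lemma 6.** *Let the coefficients, possibly random, be $L$-Lipschitz and bounded by $LR$ at $y=0$. Let $(u^l)$ be countably many solutions, started at deterministic times $s_l\in[0,T]$ with $\|u^l(s_l)\|\le R$. Then*
$$\mathbb E\sup_l\|u^l\|_{[s_l,T]}^p\le C_{p,T,L}R^p .$$

*Proof.* By monotone convergence we may assume the family is finite. For $j\ge1$, let $S_j$ be the first time at which some solution has norm $2^jR$.

Divide the solutions by $2^{j+1}R$. The rescaled coefficients are $L$-Lipschitz and bounded by $2L$ on $B=[-1,1]^n$. Apply Proposition 4 to the noise restarted at $S_j$, with $\mu_i=1$, $\kappa=\alpha/4$, $N=1$ and $\delta$ small. We may do this conditionally on any event of positive probability in $\mathcal F_{S_j}$ on which $S_j<\infty$.

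If $S_{j+1}\le S_j+\delta$, some rescaled solution goes from norm at most $1/2$ to norm $1$ within time $\delta$, while staying in $B$. On $G$ this would give
$$1\le\tfrac12+2L\delta+(1+2L)\delta^{\alpha/4},$$
which is false for small $\delta$. Therefore, for every $\lambda>0$,
$$\mathbb Ee^{-\lambda S_{j+1}}\le\big(C\exp(-\delta^{-\alpha/8})+e^{-\lambda\delta}\big)\,\mathbb Ee^{-\lambda S_j}.$$
Choose $\delta$ and then $\lambda$ so that the bracket is at most $2^{-p-1}$. Then $\mathbb P(S_j\le T)\le e^{\lambda T}2^{-(p+1)(j-1)}$, and the moment bound follows. ∎

**Proof of Theorem 1.** The differences $u^{0,g}-u^{0,f}$ solve (1.1) with the random coefficients $b(u^{0,f}+y)-b(u^{0,f})$ and $\sigma(u^{0,f}+y)-\sigma(u^{0,f})$. These are Lipschitz in $y$ and vanish at $y=0$. Apply Lemma 6. ∎

**Lemma 7.** *Under (A) or (B), solutions are global. For every countable family of solutions $u^{s,f}$, with $s\in[0,1]$ deterministic and $f$ possibly random, there is $X\ge1$ with all moments finite such that almost surely all members satisfy*
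$$\|u^{s,f}\|_{[s,1]}\le X(1+\|f\|)^2.\tag{4.1}$$
*Under (B) they also satisfy $\|u^{s,f}(t)\|\le X+C(t-s)^{-1/q}$ for $s<t\le1$.*

*Proof.* Under (A), global existence is standard. For $j\ge0$, apply Lemma 6 to the initial values $f\mathbf 1_{\|f\|\le2^j}$, and call the resulting supremum $Z_j$. Its $L^p$ norm is at most $C_p2^j$. So $X=1+4\sum_j4^{-j}Z_j$ has the required properties.

Assume (B). For large dyadic $R$, take $B=[-2R,2R]^n$, $\mu_i=1$, and a dyadic $\delta$ comparable to $R^{-q/(1-2\kappa)}$. Choose $\kappa$ so small that
$$q'<\frac{q(\alpha/2-3\kappa)}{1-2\kappa}.\tag{4.2}$$
Then $\delta^{1-\kappa}R^q\to0$ and $\delta^{\alpha/2-\kappa}R^{q'}\to0$ as $R\to\infty$. So Proposition 4 applies with a fixed $N$ and gives an event $G_R$.

With $c$ from (B), put $c_1=c\,4^{-q-1}/2$ and $T_R=3R^{-q}/(4c_1)$. Work on $G_R$ at times up to $1$, and suppose $\|u(s)\|\le R$. As long as $t\le s+T_R$ and $u$ remains in $B$, summing (3.2) gives
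$$\|J_{s,t}\sigma(u)\|\le C(1+T_R/\delta)R^{1+q'}\delta^{\alpha/2-\kappa}=o(R),$$
by (4.2). Hence $v=u-J_{s,\cdot}\sigma(u)$ solves
$$\partial_tv_i=\nu_i\Delta v_i+b_i(v)+o(R^{q+1}).$$

The function $z(t)=R-c_1R^{q+1}(t-s)$ decreases from $R$ to $R/4$ in time $T_R$. On the face $y_i=\pm z(t)$ of the cube $[-z(t),z(t)]^n$, condition (B) gives, for large $R$,
$$\pm b_i(y)+o(R^{q+1})<z'(t).$$
The maximum principle yields $\|v(t)\|\le z(t)$. To verify it, test the equations with $\operatorname{sgn}(v_i)(|v_i|-z)^+$, sum over $i$, and use Gronwall's lemma.

Thus $u$ stays below $2R$ up to time $s+T_R$, and $\|u(s+T_R)\|\le R/2$. Repeating the step shows that $u$ stays below $2R$ up to time $1$.

Let $X_0$ be the least large dyadic number such that $G_R$ holds for all dyadic $R\ge X_0$. It has all moments finite. We have shown that $u$ does not explode and that $\|u\|_{[s,1]}\le4\max(X_0,\|u(s)\|)$. Finally, for dyadic $R\ge X_0$, successive halving brings any initial norm down to $R$ within time $\sum_{R'>R}T_{R'}\le CR^{-q}$. This proves the last assertion. ∎

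## 5. Finite differences of solutions

Assume the hypotheses of Theorem 2 and fix $0<\gamma'<\gamma$. Write $F=(b,\sigma)$ and
$$\beta_j=\min(j,r+\gamma'),\qquad\Lambda(R)=1+\|DF\|_{C^{r-1,\gamma}(\{|y|\le R+2^{r+1}\})}.$$
Given solutions $u^0,\dots,u^{r+1}$, put $u^{[j]}=\sum_{i=0}^j(-1)^{j-i}\binom jiu^i$. Newton's formula gives $u^i=\sum_l\binom ilu^{[l]}$.

For a constant $\varepsilon\in(0,1]$, the fields $w_j=\varepsilon^{-\beta_j}u^{[j]}$, $0\le j\le r+1$, therefore solve a system of the form (1.1) with coefficients
$$F^j(\varepsilon,w)=\varepsilon^{-\beta_j}\sum_{i=0}^j(-1)^{j-i}\binom ji\,F\Big(\sum_{l=0}^j\binom il\varepsilon^{\beta_l}w_l\Big).$$
We treat $\varepsilon$ as one more component, with zero coefficients and Neumann boundary condition. A single system then covers all values of $\varepsilon$. Let
$$B_R=\{0\le\varepsilon\le1,\ |w_0|\le R,\ |w_j|\le1\text{ for }j\ge1\}.$$

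**Lemma 8.** *The coefficient $\mathbf F=(0,F^0,\dots,F^{r+1})$ extends continuously to $B_R$. There are exponents $(\mu_i)$ and a constant $C$, independent of $R$, such that on $B_R$*
$$|F^j|\le C\Lambda(R)\quad(j\ge1),\qquad \Big[\!\!\Big[\frac{\mathbf F(y)-\mathbf F(y')}{C\Lambda(R)}\Big]\!\!\Big]\le[\![y-y']\!].$$

*Proof.* Write $\Lambda=\Lambda(R)$. We have $F^0=F(w_0)$. Each $F^j$ is independent of $w_l$ for $l>j$. It is $C\Lambda$-Lipschitz in $w_j$, because only the term $i=j$ contains $w_j$.

Let $j\ge1$, and expand $F$ to order $r$ at $w_0$. Each term of the Taylor polynomial is
$$\varepsilon^{\beta_{l_1}+\dots+\beta_{l_p}}D^pF(w_0)[w_{l_1},\dots,w_{l_p}],\qquad l_1,\dots,l_p\ge1,$$
times a polynomial in $i$ of degree $l_1+\dots+l_p$. The $j$-th difference in $i$ annihilates this term unless $l_1+\dots+l_p\ge j$. In that case $p\ge1$ and $\beta_{l_1}+\dots+\beta_{l_p}\ge\beta_j$.

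Hence $F^j=\Pi+Z$, where $\Pi$ contains only nonnegative powers of $\varepsilon$. The part $\Pi$ is bounded and Hölder continuous with constants $C\Lambda$. The Taylor remainder satisfies
$$|Z|\le C\Lambda\varepsilon^{r+\gamma-\beta_j}\le C\Lambda\varepsilon^{\gamma-\gamma'}.$$
This proves the bound on $F^j$ and gives the extension to $\varepsilon=0$.

Consider two points at distance $h\le1$, and let $\varepsilon$ be the smaller of their first coordinates.

* If $\varepsilon\le h^{1/(2r+4)}$, both values of $Z$ are at most $C\Lambda h^{(\gamma-\gamma')/(2r+4)}$.
* Otherwise the gradient of $F^j$ between the two points is at most $C\Lambda\varepsilon^{-r-2}\le C\Lambda h^{-1/2}$.

So $F^j$ is $\zeta$-Hölder with constant $C\Lambda$, for some $\zeta=\zeta(r,\gamma,\gamma')\in(0,1]$. Let $h_j$ be the distance between $y$ and $y'$ in the coordinates $(\varepsilon,w_0,\dots,w_{j-1})$. Then
$$|F^j(y)-F^j(y')|\le C\Lambda\big(|w_j-w_j'|+\min(1,h_j)^\zeta\big).$$
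Give the components of $w_j$ the exponent $\zeta^{r+1-j}$, and give $\varepsilon$ the exponent $\zeta^{r+1}$. Raising the last inequality to the power $\zeta^{r+1-j}$ and enlarging $C$ proves the lemma. ∎

**Lemma 9.** *For each $N\ge1$ there are a random variable $X_N$ with all moments finite and a constant $C$ with the following property. Put*
$$K_R=\exp\Big(C\big(X_N+R^{1/N}+\Lambda(R)^{4/\alpha}\big)\Big).$$
*Let $u^i=u^{s,f+ih}$ for $0\le i\le r+1$, where $s\in[0,1]$ and $f,h$ are $\mathcal F_s$-measurable. Almost surely, for every dyadic $R\ge\max(1,\max_i\|u^i\|_{[s,1]})$,*
$$\|u^{[j]}\|_{[s,1]}\le K_R\|h\|^{\beta_j},\qquad1\le j\le r+1,\tag{5.1}$$
$$\|u^0(t')-P_{t'-t}u^0(t)\|\le K_R(t'-t)^{\alpha/4},\qquad s\le t\le t'\le1.\tag{5.2}$$

*Proof.* Call a dyadic pair $(R,\delta)$ *admissible* if $1\le R\le\delta^{-N}$ and $C_1\Lambda(R)\delta^{\alpha/4}\le1$, where $C_1$ is a large constant. By Lemma 8, Proposition 4 applies to $\mathbf F$ on $B_R$, with $\kappa=\alpha/4$ and with $N+1$ in place of $N$. It gives an event $G(R,\delta)$.

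Let $X_N\ge1$ be the least dyadic number such that $G(R,\delta)$ holds for all admissible pairs with $\delta\le1/X_N$. For each $\delta$ there are only $O(\log(1/\delta))$ admissible values of $R$. So $X_N$ has all moments finite.

Given $R$, take the largest admissible $\delta\le1/X_N$. Then
$$1/\delta\le C\big(X_N+R^{1/N}+\Lambda(R)^{4/\alpha}\big).$$
We apply (3.2) simultaneously to the countably many solutions $(\varepsilon,w)$ with dyadic $\varepsilon\le1$.

Suppose $\|w_j(t_1)\|\le1/2$ for all $j\ge1$. On $[t_1,t_1+\delta]$, as long as these norms are at most $1$,
$$\|w_j(t)\|\le\tfrac12+C\Lambda(R)\delta+(1+C\Lambda(R))\delta^{\alpha/4}<1 .$$
So they remain below $1$ on the whole interval. At its end, replace $\varepsilon$ by $2\varepsilon$. Since $\beta_j\ge1$, the norms are again at most $1/2$.

Initially $u^{[1]}(s)=h$ and $u^{[j]}(s)=0$ for $j\ge2$. Start with a dyadic $\varepsilon\in[2\|h\|,4\|h\|)$, or with arbitrarily small $\varepsilon$ if $h=0$.

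* If $2^{1/\delta}\varepsilon\le1$, at most $1/\delta$ steps give $\|u^{[j]}\|_{[s,1]}\le(2^{1/\delta}\varepsilon)^{\beta_j}$.
* Otherwise, trivially, $\|u^{[j]}\|_{[s,1]}\le2^jR\le2^jR\,(2^{1/\delta}\varepsilon)^{\beta_j}$.

This proves (5.1). For (5.2), take $h=0$. If $t'-t\le\delta$, apply (2.5) and (3.2) to $w_0$. If $t'-t>\delta$, use the trivial bound $2R$. ∎

## 6. Proof of Theorem 2

**Construction.** Let $E_0$ be a countable dense $\mathbb Q$-linear subspace of $E$. For rational $s$ and $f\in E_0$, put $\varphi_{s,t}f=u^{s,f}(t)$.

By (4.1) and (5.1) with $j=1$, almost surely these maps are Lipschitz on bounded sets, uniformly for $s,t$ in compact intervals. They extend to $E$, and the estimates of Lemmas 7 and 9 pass to the extension.

Let $u$ be any solution started at a deterministic time, and let $s'$ be a rational time at which it is defined. Compare $u$ with $u^{s',g}$ for $g\in E_0$. To do so, apply Lemmas 7 and 9 to the countable family of initial values $g+i(u(s')-g)$, $0\le i\le r+1$. Letting $g\to u(s')$ gives, almost surely,
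$$u(t)=\varphi_{s',t}u(s')\qquad(t\ge s').\tag{6.1}$$
In particular $\varphi_{s,t}=\varphi_{s',t}\circ\varphi_{s,s'}$ for rational $s\le s'$ and all $t\ge s'$.

For $f$ in a bounded set and times in a compact interval, there is thus a random $K$ with
$$\|\varphi_{s,t}f-\varphi_{s',t}f\|\le K\|\varphi_{s,s'}f-f\|,\qquad\|\varphi_{s,t}f-f\|\le\|P_{t-s}f-f\|+K(t-s)^{\alpha/4}.$$
So the path $t\mapsto\varphi_{s,\max(s,t)}f$ depends uniformly continuously on the rational time $s$. Hence $\varphi$ extends to a jointly continuous flow for all real $s\le t$. Letting $s'$ decrease to the starting time in (6.1) proves part 1.

**Smoothness.** We use the classical description of Hölder spaces by differences [T]. Suppose a continuous real function on $[-2,2]^{r+1}$ is bounded by $K$, and its differences of order $r+1$ with step $h$ are bounded by $K|h|^{r+\gamma'}$. Then its $C^{r,\gamma'}$ norm on $[-1,1]^{r+1}$ is at most $CK$.

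Let $\Phi=\varphi_{s,t}$ and $\|f\|\le R$. By (5.1) with $j=r+1$, this result applies to
$$x\longmapsto e^*\Big(\Phi\Big(f+\sum_{i=0}^rx_ih_i\Big)\Big)$$
for all $h_i$ in the unit ball of $E$ and all $e^*$ in the unit ball of $E^*$. We may take $K=CK_{R'}$, where $R'$ is dyadic and comparable to $X(1+R)^2$, with $X$ from (4.1).

The bounds are uniform in $e^*$. So the iterated difference quotients of $\Phi$ of each order $j\le r$ converge in $E$, to limits $D^j\Phi(f)[h_1,\dots,h_j]$. These limits are bounded by $CK$. They are multilinear, since additivity in one argument involves at most $r+1$ directions. Taylor's formula in $x_0$ gives, for $\|h\|\le1$ and $j<r$,
$$\|D^j\Phi(f+h)-D^j\Phi(f)-D^{j+1}\Phi(f)[h,\cdot]\|\le CK\|h\|^{1+\gamma'},$$
$$\|D^r\Phi(f+h)-D^r\Phi(f)\|\le CK\|h\|^{\gamma'}.$$
Thus $\Phi$ is Fréchet $C^{r,\gamma'}$ on the ball of radius $R$, with norm at most $CK_{R'}$. Taking a sequence $\gamma'\uparrow\gamma$ gives all exponents on one event.

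If $\Lambda(R)=O(R^\ell)$, the formula for $K_{R'}$ with $N\ge\max(1,2/p)$ gives part 4.

**Compactness.** By (5.2), as $h\downarrow0$,
$$\varphi_{s,t}f=P_h\varphi_{s,t-h}f+O(h^{\alpha/4})$$
uniformly for $f$ in a bounded set. Since $P_h$ is compact, the image of that set is totally bounded. Under (B), the set $\varphi_{s,(s+t)/2}(E)$ is bounded by Lemma 7. This completes part 3, almost surely.

**Perfection.** We use a standard device; compare [AS]. Choose a Borel version of $\varphi$ that equals the heat flow $P_{t-s}$ on the exceptional null set. Let $\Psi(h,\omega)$ be the flow $(s,t)\mapsto\varphi_{s-h,t-h}(\theta_h\omega)$. By uniqueness of solutions, $\Psi(h,\omega)=\varphi(\omega)$ almost surely for each fixed $h$.

Let $\Omega_0$ be the set of $\omega$ for which $\Psi(\cdot,\omega)$ is constant Lebesgue-almost everywhere, and let $\tilde\varphi(\omega)$ be that constant. A continuous flow is determined by countably many real evaluations, so $\Omega_0$ and $\tilde\varphi$ are measurable. By Fubini's theorem, $\mathbb P(\Omega_0)=1$ and $\tilde\varphi=\varphi$ almost surely.

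Translation invariance of Lebesgue measure shows that $\Omega_0$ is invariant under every $\theta_h$. It also gives $\tilde\varphi_{s,t}(\theta_h\omega)=\tilde\varphi_{s+h,t+h}(\omega)$ on $\Omega_0$. Each $\tilde\varphi(\omega)$ is a time shift of some $\varphi(\omega')$, so it has the same continuity, smoothness and compactness. Off $\Omega_0$, let $\tilde\varphi$ be the heat flow. Then $\tilde\varphi$ has all the stated properties. ∎

## 7. Proof of Theorem 3

Call a positive random variable $K$ *tempered* if $j^{-1}\log K\circ\Theta^j\to0$ almost surely as $j\to\pm\infty$. Put
$$A_j=D\varphi_{j,j+1}(Y_j),\qquad N_j(x)=\varphi_{j,j+1}(Y_j+x)-Y_{j+1}-A_jx .$$
Let $H$ be $1+\|A_0\|$ plus the $C^{r,\gamma'}$ norm of $N_0$ on the unit ball.

Apply Theorem 2(4) with an exponent in $(8\ell/\alpha,p)$ and use Hölder's inequality. This shows that $\log H$ is integrable, so $H$ is tempered. Under (B), Lemma 7 gives $\|Y_1\|\le X+C$, so $Y$ has all moments. The operator $A_0$ is strongly measurable. It is compact, being the derivative of a compact map.

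**The linear dynamics.** We use the semi-invertible multiplicative ergodic theorem [GTQ, GVR1] in the following form. Consider a strongly measurable cocycle of compact operators on a separable Banach space, over an ergodic invertible base, with $\log^+\|A_0\|$ integrable. Its finite exponents have finite multiplicity and no finite accumulation point. If $\lambda\in\mathbb R$ is not an exponent, there are $a>0$ and a measurable equivariant splitting $E=U\oplus S$ such that:

* $\dim U<\infty$, and $A_0:U\to U\circ\Theta$ is invertible;
* the projections $\Pi^u$ and $\Pi^s$ are bounded by a tempered random variable;
* as $j\to\infty$, $\|A^{(j)}x\|=O(e^{(\lambda-a)j})$ for $x\in S$, and $\|A^{(-j)}x\|=O(e^{-(\lambda+a)j})$ for $x\in U$.

Here $A^{(j)}$ is the linear evolution from time $0$ to time $j$. By the uniform boundedness principle,
$$K_0=\max\Big(1,\ \sup_{j\ge0}e^{-(\lambda-a)j}\|A^{(j)}|_S\|,\ \sup_{j\ge0}e^{(\lambda+a)j}\|A^{(-j)}|_U\|\Big)$$
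is finite.

The cocycle identity gives $K_0\le C(1+\|A_0\|)\,K_0\circ\Theta$. So $\log K_0-\log K_0\circ\Theta$ has an integrable positive part, and its forward and backward ergodic averages converge almost surely. These averages telescope and tend to zero in probability. Hence $K_0$ is tempered.

Define
$$\Gamma(j,i)=\begin{cases}A_{j-1}\cdots A_i\,\Pi^s_i,&j\ge i,\\ -\big(A_{i-1}\cdots A_j|_{U_j}\big)^{-1}\Pi^u_i,&j<i.\end{cases}$$
There is a tempered $K\ge H$ such that
$$\|\Gamma(j,i)\|\le(K\circ\Theta^i)\,e^{\lambda(j-i)-a|j-i|}.\tag{7.1}$$
Put $\varepsilon=|\lambda|\gamma'/2$ and $\hat K=\sup_ie^{-\varepsilon|i|}K\circ\Theta^i$. Then $\hat K<\infty$ and $\hat K\circ\Theta^{\pm1}\le e^\varepsilon\hat K$.

**The Lyapunov–Perron map.** Let $\mathbb J=\{j\ge0\}$ if $\lambda<0$, and $\mathbb J=\{j\le0\}$ if $\lambda>0$. Let $\mathcal X$ be the Banach space of sequences $(x_j)_{j\in\mathbb J}$ with finite norm $\sup_je^{-\lambda j}\|x_j\|$. On its unit ball, define
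$$\mathcal T(x)_j=\sum_{i:\ i,\,i+1\in\mathbb J}\Gamma(j,i+1)N_i(x_i).$$

Since $N_i(0)=0$ and $DN_i(0)=0$, the maps $z\mapsto e^{\varepsilon|i|-\lambda i}N_i(e^{\lambda i}z)$ have $C^{r,\gamma'}$ norm on the unit ball at most
$$C\hat Ke^{(2\varepsilon-|\lambda|\gamma')|i|}=C\hat K .$$
By (7.1), the remaining factors satisfy
$$e^{-\lambda j+\lambda i-\varepsilon|i|}\|\Gamma(j,i+1)\|\le C\hat Ke^{-a|j-i|}.$$
Hence $\mathcal T$ is $C^{r,\gamma'}$ with norm at most $C\hat K^2$. Also $\mathcal T(0)=0$ and $D\mathcal T(0)=0$.

For a suitable constant $C\ge1$, put $\rho=(C\hat K^2)^{-1/\gamma'}$, so that $\|D\mathcal T\|\le1/2$ on the open ball of radius $\rho$. Then $\mathrm{id}-\mathcal T$ is a $C^{r,\gamma'}$ diffeomorphism from this ball onto an open neighbourhood $\mathcal U$ of $0$.

The definition of $\Gamma$ gives $\mathcal T(x)_{j+1}-A_j\mathcal T(x)_j=N_j(x_j)$. So $(Y_j+x_j)$ is an orbit exactly when $y=x-\mathcal T(x)$ satisfies $y_{j+1}=A_jy_j$. By (7.1) and temperedness, the solutions of this linear equation in $\mathcal X$ are exactly the sequences
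$$L\xi=(A^{(j)}\xi)_{j\in\mathbb J},$$
with $\xi\in S$ if $\lambda<0$ and $\xi\in U$ if $\lambda>0$. The linear map $L$ is bounded. In both cases $\mathcal T(x)_0$ lies in the complementary subspace.

The graph representation therefore holds with
$$V=L^{-1}(\mathcal U),\qquad\psi(\xi)=\mathcal T\big((\mathrm{id}-\mathcal T)^{-1}L\xi\big)_0 .$$

Finally, $\rho\circ\Theta^{\pm1}\ge e^{-2\varepsilon/\gamma'}\rho=e^{-|\lambda|}\rho$. Dropping the term $x_0$ from a sequence and reindexing multiplies its norm by at most $e^{-|\lambda|}$. This proves the two invariance statements. ∎
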